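\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{A short proof of the finiteness of planar central configurations of five bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof that five positive masses have finitely many planar central
configurations up to rotation, translation and scaling. It uses neither the sixteen
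diagrams of Albouy and Kaloshin nor any machine computation. On a complex curve of
solutions through a physical configuration, we show that the product $\Delta$ of the
mutual distances vanishes wherever one of them has a pole, which is impossible on a
compact Riemann surface. At a pole where $\Delta$ does not vanish, the rescaled limit
positions are essentially forced to be balanced on every horizontal and every vertical
line. This leaves three patterns, which we exclude by torque identities and a lower
bound for the potential.

\medskip\noindent
\textbf{Keywords:} central configurations, five-body problem, Smale's sixth problem,
algebraic curves, Puiseux series

\smallskip\noindent
\textbf{2020 Mathematics Subject Classification:} 70F10, 70F15, 14H05
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Smale's sixth problem asks whether $n$ given positive masses have only finitely many
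relative equilibria in the plane. For $n=5$ the answer is yes, by three long proofs that
appeared in October 2026. This paper gives a short and self-contained one.

Distinct points $q_1,\dots,q_n\in\R^2$ with masses $m_1,\dots,m_n>0$ and centre of mass
$q_G$ form a \emph{central configuration} if, for some real $\lambda$,
\begin{equation}\label{eq:cc}
 \lambda(q_k-q_G)=\sum_{l\ne k}m_l\,\frac{q_k-q_l}{|q_k-q_l|^3},\qquad k=1,\dots,n.
\end{equation}
They are counted up to rotation, translation and scaling.

\subsection*{Background and earlier proofs}
The question goes back to Chazy and Wintner \cite{Win41} and is part of Smale's list
\cite{Sma98}. Hampton and Moeckel \cite{HM06} answered it for four bodies. Albouy and
Kaloshin \cite{AK12} answered it for five bodies when the masses avoid an algebraic set
of codimension two. They follow a hypothetical complex family of solutions to infinity,
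and show that the dominant positions and forces then form one of sixteen diagrams.

All three proofs for arbitrary positive masses start from these diagrams. Tomar
\cite{Tom26} determines the possible valuations of the distances, and shows by computer
algebra that they cannot sum to zero. He treats the remaining masses separately, some of
them by interval arithmetic. Chen and Tong \cite{CT26a} analyse nine diagrams, three of
them with computer assistance, and conclude by considering the product of all the
distances. The most economical of the three is the proof of Liu and Liu \cite{LL26}. It
treats eight diagrams in turn, using a lower bound for the potential, asymptotic
estimates, local analytic reductions and a polynomial elimination.

\subsection*{Main result}
The algebraic set $A_m$ and its positive points are defined in Section~\ref{sec:frame}.

\begin{theorem}\label{thm:main}
For all $m_1,\dots,m_5>0$, the planar five-body problem has finitely many central
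configurations up to rotation, translation and scaling. Moreover, every positive point
of $A_m$ is isolated in $A_m$.
\end{theorem}

The first assertion is the main theorem of \cite{CT26a}, without its computational
hypotheses. The second is the stronger form given in \cite{LL26}. The only outside
results we use are textbook facts on algebraic curves and the inverse function theorem.

\subsection*{Difficulties and contributions}
The length of the earlier proofs has two sources: the classification of the limits, and
the degenerate cases within each diagram. We shorten both.
\begin{enumerate}
\item[(1)] \textbf{Positions instead of forces.} We examine only those points at infinity
where the product $\Delta$ of the distances does not vanish, and we rescale by the size
of the \emph{positions}. If a force at this scale acts between two horizontal lines of
the limit picture, then three distances are so small that $\Delta$ vanishes, apart from
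one borderline case. So each horizontal line has its centre of mass on the vertical
axis, and vice versa. Five points can satisfy this in only three ways
(Section~\ref{sec:reduction}). This replaces the sixteen diagrams, and also the analysis
of orders for Diagrams~5 and~9 in \cite{CT26a}.
\item[(2)] \textbf{One argument for each pattern.} Collapsing and non-collapsing
triangles are treated together. We never need the mass relations of the collapsing
triangles, or the Euler quintics. The degenerate cases that remain are settled by
inequalities in a few lines.
\end{enumerate}

Several ingredients are borrowed. The complex equations, the constancy of the potential
and the use of products of distances come from \cite{AK12}. So do the summation of the
equations over a cluster, and the torque arguments in Lemmas~\ref{lem:wing}
and~\ref{lem:masses}. The choice of $\Delta$ is that of Chen and Tong \cite{CT26a}.
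Lemma~\ref{lem:wingU} adapts their inertia identity, the parametrization in
Lemma~\ref{lem:sym} is theirs, and our last computation does by hand a fourth-order
calculation that they do by machine. The lower bound $c\ge e$ of Lemma~\ref{lem:c} is the
main tool of Liu and Liu \cite{LL26}, and also appears in \cite{CT26b}. Liu and Liu apply
it, as we do, to the rectangle and to collapsing and Lagrange triangles. They also
exclude Euler limits by a partial Hessian argument with a separate degenerate case, which
is the plan of Section~\ref{sec:pair}.

\subsection*{Organization}
Section~\ref{sec:frame} sets up the equations, and Section~\ref{sec:reduction} derives
the three patterns. Section~\ref{sec:global} deduces Theorem~\ref{thm:main} from their
exclusion, which is carried out in Sections~\ref{sec:rect}--\ref{sec:butterfly}.

\section{The complex equations}\label{sec:frame}

\subsection{Normalized central configurations}
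Scaling all the masses does not affect the problem, so we assume throughout that
\[
 m_1+\dots+m_5=1.
\]
Write $z_{kl}=z_k-z_l$, $w_{kl}=w_k-w_l$ and $\delta_{lk}=\delta_{kl}$. Let
$A_m\subset\C^{20}$ be the set of $(z,w,\delta)$ that satisfy $z_{12}=w_{12}$ and
\begin{equation}\label{eq:system}
 z_k=\sum_{l\ne k}m_lZ_{kl},\qquad w_k=\sum_{l\ne k}m_lW_{kl},\qquad
 \delta_{kl}^2z_{kl}w_{kl}=1,
\end{equation}
where
\[
 Z_{kl}=\delta_{kl}^3z_{kl}=\frac{\delta_{kl}}{w_{kl}},\qquad
 W_{kl}=\delta_{kl}^3w_{kl}=\frac{\delta_{kl}}{z_{kl}}.
\]
We refer to the first two equations as the \emph{$z$-equation} and the
\emph{$w$-equation} of body $k$. Put $r_{kl}=1/\delta_{kl}$ and
$\Delta=\prod_{k<l}r_{kl}$.

A point of $A_m$ is \emph{positive} if $w_k=\bar z_k$ and $\delta_{kl}>0$ for all $k,l$.
Pairing \eqref{eq:cc} with $m_k(q_k-q_G)$ and summing shows that $\lambda>0$. Hence every
central configuration can be translated, scaled and rotated so that $q_G=0$, $\lambda=1$
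and $q_1-q_2$ is horizontal. It then gives a positive point, with
$z_k=q_k\in\R^2=\C$.

Since $Z_{kl}$ is antisymmetric, every set $S$ of bodies satisfies
\begin{equation}\label{eq:cluster}
 \sum_{k\in S}m_kz_k=\sum_{k\in S,\ l\notin S}m_km_lZ_{kl},
\end{equation}
and likewise for $w$. In particular $\sum_km_kz_k=\sum_km_kw_k=0$.

\subsection{The value of the potential}
For a set $S$ of bodies put
\[
 M_S=\sum_{k\in S}m_k,\qquad e_S=\sum_{k<l\text{ in }S}m_km_l,\qquad
 U_S=\sum_{k<l\text{ in }S}m_km_l\delta_{kl}.
\]
We write $e$ and $U$ when $S$ consists of all five bodies. The moment of inertia is
$I=\sum_km_kz_kw_k=\sum_{k<l}m_km_lr_{kl}^2$.

\begin{lemma}\label{lem:c}
Let $\Gamma\subset A_m$ be an irreducible curve through a positive point. Then $U$ is
equal on $\Gamma$ to a real constant $c\ge e$, and some $r_{kl}$ is not constant on
$\Gamma$.
\end{lemma}

\begin{proof}
Multiplying the $z$-equations by $m_kw_k$ and summing gives $I=U$. The last equation in
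\eqref{eq:system} gives
\begin{equation}\label{eq:ddelta}
 -2\,d\delta_{kl}=W_{kl}\,dz_{kl}+Z_{kl}\,dw_{kl}.
\end{equation}
Hence $-2\,dU=\sum_km_k(w_k\,dz_k+z_k\,dw_k)=dI=dU$ along $\Gamma$, and $U$ is constant.
At the positive point,
\[
 3c=2U+I=\sum_{k<l}m_km_l\Bigl(\frac2{r_{kl}}+r_{kl}^2\Bigr)\ge3e.
\]

Suppose that all the $r_{kl}$ are constant. Then $z_{12}=w_{12}=\pm r_{12}$ is constant.
For $k\ge3$, so are $z_{1k}w_{1k}=r_{1k}^2$ and
$z_{1k}+w_{1k}=(r_{12}^2+r_{1k}^2-r_{2k}^2)/z_{12}$. Thus all the differences $z_{1k}$,
$w_{1k}$ are constant. As the centre of mass is $0$, $\Gamma$ would be a point.
\end{proof}

To compare limits with $e$ we use the inequality
\begin{equation}\label{eq:amgm}
 x^{2/3}\le\tfrac13(1+2x)\qquad(x\ge0).
\end{equation}

\begin{lemma}\label{lem:split}
If $P$ and $T$ are nonempty and partition the bodies, then
$e_PM_P^{-1/3}+e_TM_T^{-1/3}<e$.
\end{lemma}

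\begin{proof}
By \eqref{eq:amgm} and $e_P\le M_P^2/2$,
\[
 e_PM_P^{-1/3}\le\frac{e_P}{3M_P}(1+2M_P)=e_P+\frac{e_PM_T}{3M_P}\le e_P+\tfrac16M_PM_T.
\]
Add the same inequality for $T$, and use $e=e_P+e_T+M_PM_T$.
\end{proof}

\section{Reduction to three patterns}\label{sec:reduction}

\subsection{Expanding germs}
Fix a curve $\Gamma$ as in Lemma~\ref{lem:c}, and let $X$ be the compact Riemann surface
that normalizes its projective closure. At a point of $X$ with local parameter $s$, the
coordinates are Laurent series in $s$. We call this solution of \eqref{eq:system} a
\emph{germ}, and work in the field of convergent Puiseux series in $s$.

Put $\|f\|=2^{-\ord f}$. Then $\|f+g\|\le\max(\|f\|,\|g\|)$, with equality if
$\|f\|\ne\|g\|$. We write $f=O(g)$ for $\|f\|\le\|g\|$, $f=o(g)$ for $\|f\|<\|g\|$, and
$f\sim g$ for $f-g=o(g)$. If $f=O(1)$, its limit as $s\to0$ is denoted by $f^0$. Single
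bars denote the usual modulus of a complex number. Put
\[
 \rho_{kl}=\|r_{kl}\|,\qquad\text{so that}\qquad \rho_{kl}^2=\|z_{kl}\|\,\|w_{kl}\|.
\]
Since $U$ is constant,
\begin{equation}\label{eq:twice}
 \text{if }\min\rho_{kl}<1,\text{ this minimum is attained by at least two pairs.}
\end{equation}

\begin{definition}
A germ is \emph{expanding} if some $\rho_{kl}>1$ and $\|\Delta\|\ge1$.
\end{definition}

Consider an expanding germ. From now on we drop the condition $z_{12}=w_{12}$. We are
then free to renumber the bodies, to exchange $z$ and $w$, and to \emph{rotate}, that is,
to replace $(z,w)$ by $(\theta z,\theta^{-1}w)$ for a nonzero series $\theta$. Rotate so
that
\[
 \max_k\|z_k\|=\max_k\|w_k\|=:R.
\]
All $\rho_{kl}$ are at most $R$, so $R>1$. Choose a series $t$ with $\|t\|=1/R$, and put
\[
 \zeta_k=(tz_k)^0,\qquad \eta_k=(tw_k)^0.
\]
Neither $\zeta$ nor $\eta$ is the zero vector, and
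$\sum_km_k\zeta_k=\sum_km_k\eta_k=0$.

Call a pair $kl$ \emph{crossed} if $\rho_{kl}=R$, or equivalently if $\zeta_k\ne\zeta_l$
and $\eta_k\ne\eta_l$. For a crossed pair, $\|\delta_{kl}\|=R^{-1}$ and
$Z_{kl},W_{kl}=O(t^2)$. For every pair, $\|Z_{kl}\|\le R\rho_{kl}^{-3}$ and
$\|W_{kl}\|\le R\rho_{kl}^{-3}$.

\subsection{Rows and columns}

\begin{proposition}\label{prop:patterns}
Up to renumbering and exchanging $z$ and $w$, an expanding germ has one of the following
patterns.
\begin{enumerate}
\item[\textup{(I)}] \emph{Rectangle.} The numbers $\zeta_1=\zeta_2\ne\zeta_3=\zeta_4$ and
$\eta_1=\eta_4\ne\eta_2=\eta_3$ are nonzero, the point $(\zeta_5,\eta_5)$ is $(0,0)$ or
$(\zeta_1,\eta_1)$, and for all pairs
\begin{equation}\label{eq:weak}
 \eta_k\ne\eta_l\ \Longrightarrow\ \|Z_{kl}\|<R,\qquad\quad
 \zeta_k\ne\zeta_l\ \Longrightarrow\ \|W_{kl}\|<R.
\end{equation}
\item[\textup{(II)}] \emph{Pair and triangle.} The nonzero limit coordinates are exactly
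$\zeta_1,\zeta_2,\eta_3,\eta_4,\eta_5$.
\item[\textup{(III)}] \emph{Butterfly.} The nonzero limit coordinates are exactly
$\zeta_1,\zeta_2,\eta_3,\eta_4$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{First suppose that \eqref{eq:weak} holds.} A \emph{row} is a class of bodies with
the same $\eta_k$, and a \emph{column} is a class with the same $\zeta_k$. By
\eqref{eq:cluster} and \eqref{eq:weak},
\[
 \sum m_k\zeta_k=0\ \text{ over each row},\qquad \sum m_k\eta_k=0\ \text{ over each column}.
\]
Let $S$ be the set of bodies with $\zeta_k\eta_k\ne0$. At least two bodies have
$\zeta_k\ne0$, and at least two have $\eta_k\ne0$. So if $S$ is empty, the pattern is
(II) or (III).

Let $S$ be nonempty. The masses are positive, so a row or column that meets $S$ contains
at least two bodies of $S$ with different limit points. Three such rows, or three such
columns, would need six bodies. Hence $S$ meets exactly two rows and two columns, and
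occupies all four intersections. If the fifth body belongs to $S$, it doubles a corner.
If not, it lies at the origin: otherwise it would be alone in the column $\zeta=0$ with
$\eta_5\ne0$, or alone in the row $\eta=0$ with $\zeta_5\ne0$. This is (I).

\emph{Now suppose that \eqref{eq:weak} fails,} say $\eta_k\ne\eta_l$ and
$\|Z_{kl}\|\ge R$. From $Z_{kl}=\delta_{kl}/w_{kl}$ we get $\rho_{kl}\le R^{-2}$, so
$\|W_{kl}\|=R\rho_{kl}^{-3}\ge R^7$. Call a pair $ij$ \emph{strong} if
$\|W_{ij}\|\ge R^7$. A strong pair has $\rho_{ij}\le R^{-2}$. Four strong pairs would
give $\|\Delta\|\le R^{-8}R^6<1$, so there are at most three. By the $w$-equations, no
body lies in exactly one strong pair. The strong pairs therefore form a triangle, say
$345$. It contains the pair $kl$, so two of its sides have $\|w_{ij}\|=R$, and hence
$\|z_{ij}\|\le R^{-5}$. Thus $\zeta_3=\zeta_4=\zeta_5$.

The product of the $\rho_{ij}$ over the other seven pairs is at least $R^6$. So each of
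them is at least $1$, and if one equals $1$, the other six pairs are crossed. The numbers
$\zeta_1,\zeta_2$ cannot both vanish, since then $\zeta=0$. Say $\zeta_1\ne0$. The
$z$-equation of body $1$ provides a body $j$ with $\|Z_{1j}\|\ge R$. This forces
$\rho_{1j}=1$ and $\|z_{1j}\|=R$, so $\|W_{1j}\|=R^{-1}$. The other pairs containing $1$
are crossed, and the $w$-equation of body $1$ gives $\eta_1=0$.

If $j\ne2$, all the pairs containing $2$ are crossed. Then $\eta_2=0=\eta_1$, although
$12$ is crossed. So $j=2$, and $\eta_2=0$ as for body $1$. The six pairs between
$\{1,2\}$ and $\{3,4,5\}$ are crossed, so $\eta_3,\eta_4,\eta_5\ne0$, and
\eqref{eq:cluster} gives $m_1\zeta_1+m_2\zeta_2=0$. Hence $\zeta_2\ne0$ and
$\zeta_3=\zeta_4=\zeta_5=0$. This is (II).
\end{proof}

\section{The global argument}\label{sec:global}

\begin{theorem}\label{thm:local}
An irreducible curve in $A_m$ through a positive point has no expanding germ.
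\end{theorem}

In view of Proposition~\ref{prop:patterns}, this follows from
Propositions~\ref{prop:rect}, \ref{prop:pair} and~\ref{prop:butterfly} below.
Table~\ref{tab:patterns} summarizes them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a positive point is not isolated in $A_m$. It then lies on an irreducible
curve $\Gamma\subset A_m$, and $\Delta$ is a nonzero meromorphic function on the compact
surface $X$. If $\Delta$ is not constant, it has a pole, and the germ there is expanding.
If $\Delta$ is constant, take a pole of the nonconstant $r_{kl}$ given by
Lemma~\ref{lem:c}. The germ there is again expanding. Both cases contradict
Theorem~\ref{thm:local}. So the positive points are isolated, and an algebraic set has
only finitely many isolated points.
\end{proof}

\begin{table}[ht]
\centering\small
\begin{tabular}{llp{7.4cm}}
\hline
pattern & diagrams of \cite{AK12} & reason for exclusion\\
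\hline
(I) rectangle & 3 & the limit of $U$ is smaller than $e$\\
(II) pair and triangle & 1, 2, 4 & the bound $c\ge e$ leaves an Euler triangle, which
cannot absorb the force from the pair\\
(III) butterfly & 6, 7, 8 & the torque and the bound $c\ge e$ leave two symmetric wings,
for which the torque fails at order four\\
\hline
\end{tabular}
\caption{The three patterns. The middle column is for comparison only.}
\label{tab:patterns}
\end{table}

\section{The rectangle}\label{sec:rect}

Here the potential alone is decisive, once a doubled corner has been ruled out.

\begin{proposition}\label{prop:rect}
Pattern \textup{(I)} does not occur.
\end{proposition}

\begin{proof}
\emph{Suppose that $(\zeta_5,\eta_5)=(\zeta_1,\eta_1)$.} The pairs $13$, $35$, $24$ are
crossed. By \eqref{eq:weak}, the equations of body $3$ read $z_3=m_2Z_{32}+o(1/t)$ and
$w_3=m_4W_{34}+o(1/t)$, so $\rho_{23}=\rho_{34}=1$. Since $\|w_{12}\|=\|w_{25}\|=R$ and
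$\|w_{15}\|<R$, the relation $z_{15}=z_{12}+z_{25}$ shows that
\begin{equation}\label{eq:corner}
 \rho_{12}=\rho_{25}\ \Longrightarrow\ \rho_{15}<\rho_{12}.
\end{equation}
The $w$-equation of body $2$ is $w_2=m_1W_{21}+m_5W_{25}+o(1/t)$. So if one of
$\rho_{12},\rho_{25}$ is less than $1$, they are equal, and both exceed $\rho_{15}$. The
same holds for $\rho_{14},\rho_{45}$, by the $z$-equation of body $4$. A minimum less
than $1$ could therefore be attained only by the pair $15$. By \eqref{eq:twice}, all
$\rho_{kl}\ge1$.

It follows that $\|W_{15}\|\le\|w_{15}\|<R$. The $w$-equations of bodies $1$ and $5$
become $w_1=m_2W_{12}+o(1/t)$ and $w_5=m_2W_{52}+o(1/t)$, so $\rho_{12}=\rho_{25}=1$. Now
\eqref{eq:corner} gives $\rho_{15}<1$, a contradiction.

\emph{Suppose that $(\zeta_5,\eta_5)=(0,0)$.} All pairs other than the four sides $12$,
$23$, $34$, $14$ are crossed. By \eqref{eq:weak}, the difference of the $z$-equations of
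bodies $1$ and $4$ is $z_{14}=(m_1+m_4)Z_{14}+o(z_{14})$. Thus $r_{14}^3\to m_1+m_4$, and
similarly for the other sides. Put $H(x,y)=xy/(x+y)$. By \eqref{eq:amgm},
\[
 c\le\sum_{\text{sides}}H(m_k,m_l)\,(m_k+m_l)^{2/3}
 \le\tfrac23\Sigma+\tfrac13\sum_{\text{sides}}H(m_k,m_l),
 \qquad \Sigma:=\sum_{\text{sides}}m_km_l.
\]
The function $H$ is concave and homogeneous of degree one, hence superadditive. With
$\Sigma'=m_1m_3+m_2m_4$ and $N=1-m_5$, this gives
\[
 \sum_{\text{sides}}H(m_k,m_l)\le H(m_1+m_4,m_2+m_3)+H(m_1+m_2,m_3+m_4)
 =\frac{\Sigma+2\Sigma'}N.
\]
As $1/N=1+m_5/N$ and $\Sigma+2\Sigma'\le N^2$, we obtain
\[
 c\le\Sigma+\tfrac23\Sigma'+\tfrac13m_5N<\Sigma+\Sigma'+m_5N=e,
\]
contrary to Lemma~\ref{lem:c}.
\end{proof}

\begin{remark}
The positive point is needed here. For masses proportional to $(4,4,4,4,1)$, a change of
signs in Roberts' continuum \cite{Rob99} gives a curve in $A_m$ \cite[pp.~543--544]{AK12},
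and this curve has an end of pattern (I).
\end{remark}

\section{The pair and the triangle}\label{sec:pair}

\begin{proposition}\label{prop:pair}
Pattern \textup{(II)} does not occur.
\end{proposition}

Assume that it does, and put $P=\{1,2\}$, $T=\{3,4,5\}$. The six pairs between $P$ and
$T$ are crossed, and $\|z_{12}\|=R$. The $z$-equations of $P$ give
$z_{12}(1-M_P\delta_{12}^3)=O(t^2)$, so $r_{12}^3\to M_P$ and $W_{12}=O(t)$. The
$w$-equations of $P$ and \eqref{eq:cluster} then give
\begin{equation}\label{eq:pair}
 w_1,w_2=O(t),\qquad m_1z_1+m_2z_2=O(t^2).
\end{equation}
Moreover $c=m_1m_2\delta_{12}^0+U_T^0$. By Lemmas~\ref{lem:c} and~\ref{lem:split},
\begin{equation}\label{eq:big}
 |U_T^0|>e_TM_T^{-1/3}.
\end{equation}

\subsection{The limiting triangle}

\begin{lemma}\label{lem:triangle}
Every side $kl$ of $T$ has $\|w_{kl}\|=R$ and $\|z_{kl}\|=R^{-1}$, and $z_k=O(t)$ for
$k\in T$.
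\end{lemma}

\begin{proof}
Suppose that some side has $\rho_{kl}<1$. By \eqref{eq:twice} two sides do, say $34$ and
$35$. If $\rho_{45}\ge1$, the $w$-equations of bodies $4$ and $5$ give
$\|W_{34}\|,\|W_{35}\|\le R$, hence $\|w_{34}\|,\|w_{35}\|<R$. Then
$\eta_3=\eta_4=\eta_5\ne0$, contrary to $\sum m_k\eta_k=0$. So all three sides tend to
$0$. Let $z_T$ be the centre of mass of $z_3,z_4,z_5$. Multiplying the $w$-equations of
$T$ by $m_k(z_k-z_T)$ and summing gives
\[
 M_T^{-1}\sum_{k<l\text{ in }T}m_km_lr_{kl}^2=U_T+O(t).
\]
Thus $U_T^0=0$, contrary to \eqref{eq:big}.

So every side has $\rho_{kl}\ge1$. Since $\|w_k\|=R$, each $k\in T$ lies on a side with
$\|W_{kl}\|\ge R$, and such a side has $\|w_{kl}\|=R$ and $\|z_{kl}\|=R^{-1}$. There are
at least two such sides. The third has $\|z_{kl}\|\le R^{-1}$ and $\rho_{kl}\ge1$, so it
is of the same kind. The $z$-equations of $T$ now give $z_k=O(t)$.
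\end{proof}

We may choose $t$ so that $t^2=-1/(z_1w_5)$. For $k\in T$ put
\[
 x_k=w_5z_k,\qquad y_k=w_k/w_5,\qquad \xi_k=y_k^0.
\]
Then $r_{kl}^2=(x_k-x_l)(y_k-y_l)$ on $T$. The limits $x_k^0$ are distinct, and the
$\xi_k$ are distinct and nonzero. By \eqref{eq:pair} and Lemma~\ref{lem:triangle},
\[
 r_{1k}^2=t^{-2}y_k\,(1+O(t^2)),\qquad r_{2k}^2=-\frac{m_1}{m_2}\,r_{1k}^2\,(1+O(t^2)).
\]
Hence, for a suitable holomorphic branch of the square root near each $\xi_k$,
\[
 m_1\delta_{1k}+m_2\delta_{2k}=t\,g_ky_k^{-1/2}+O(t^3),\qquad
 g_k=m_1\pm im_2\sqrt{m_2/m_1}.
\]
The three constants $g_k$ have the same modulus, and at least two of them are equal.

On vectors indexed by $T$, define
\[
 (Lv)_k=\sum_{l\in T\setminus\{k\}}m_l\delta_{kl}^3(v_k-v_l),\qquad
 \langle v,v'\rangle=\sum_{k\in T}m_kv_kv'_k.
\]
The matrix $L$ is symmetric for this bilinear form and annihilates $\one=(1,1,1)$. For
$j\in P$ we have $w_5Z_{kj}=\delta_{kj}y_k^{-1}(1+O(t^2))$. The equations of $T$
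therefore become
\begin{equation}\label{eq:T}
 (x-Lx)_k=t\,g_ky_k^{-3/2}+O(t^3),\qquad y-Ly=O(t^3).
\end{equation}
Since $\langle y,x-Lx\rangle=\langle x,y-Ly\rangle$ and $\langle\one,Ly\rangle=0$, they
imply
\begin{equation}\label{eq:Phi}
 \Phi(y):=\sum_{k\in T}m_kg_ky_k^{-1/2}=O(t^2),\qquad \langle\one,y\rangle=O(t^3).
\end{equation}

In the limit, $L^0$ fixes $x^0$ and $\xi$. Both vectors lie in the plane $\one^\perp$,
and $U_T^0=\langle x^0,L^0\xi\rangle=\langle x^0,\xi\rangle$. If they were independent,
$L^0$ would be the projection onto $\one^\perp$ along $\one$. Its off-diagonal entries
would give $(\delta_{kl}^0)^3=1/M_T$, contrary to \eqref{eq:big}. Hence
\begin{equation}\label{eq:collinear}
 \xi=\kappa^2x^0\ \text{ for some }\kappa\ne0,\qquad
 \langle\xi,\xi\rangle=\kappa^2U_T^0\ne0.
\end{equation}

\subsection{Two nondegeneracy statements}

\begin{lemma}\label{lem:nondeg}
\textup{(a)} The matrix $L^0$ has rank two.
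\textup{(b)} The three numbers $h_k=g_k\xi_k^{-3/2}$ are not all equal.
\end{lemma}

\begin{proof}
Put $d_3=\xi_4-\xi_5$, $d_4=\xi_5-\xi_3$, $d_5=\xi_3-\xi_4$. By \eqref{eq:collinear},
$\delta_{kl}^0=\epsilon_n\kappa/d_n$ with $\epsilon_n=\pm1$, where $\{k,l,n\}=T$. We do
not use the normalization $\xi_5=1$ in this proof, so we may permute $3,4,5$ cyclically.

(a) Otherwise $L^0$ has rank one. It is symmetric and fixes $\xi$, so
$L^0v=\langle\xi,v\rangle\,\xi/\langle\xi,\xi\rangle$. Thus
$(\delta_{kl}^0)^3=-\xi_k\xi_l/\langle\xi,\xi\rangle$, which means that
$\xi_n=\nu\epsilon_nd_n^3$ for a constant $\nu\ne0$. The identity $\sum\xi_nd_n=0$
becomes $\sum\epsilon_nd_n^4=0$. Renumbering, and changing the sign of $\kappa$ if
necessary, we may assume $\epsilon_3=\epsilon_4=1$. Recall that $d_5=-d_3-d_4$.

If $\epsilon_5=1$, the relation is $2(d_3^2+d_3d_4+d_4^2)^2=0$. Then $d_3^3=d_4^3$, so
$\xi_3=\xi_4$, which is false.

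If $\epsilon_5=-1$, the relation is $2d_3^2+3d_3d_4+2d_4^2=0$. Then $|d_3|=|d_4|$ and
$d_3d_4=2d_5^2$, so that $d_3^3+d_4^3=5d_5^3$. In terms of $\xi$,
\[
 |\xi_3|=|\xi_4|>|\xi_5|,\qquad \xi_3+\xi_4+5\xi_5=0.
\]
The numbers $\xi_3,\xi_4$ have equal modulus and are neither equal nor opposite, so they
are independent over $\R$. Comparison with $\sum m_k\xi_k=0$ gives $m_5=5m_3=5m_4$. But
then the term $k=5$ of $\Phi(\xi)$ has larger modulus than the other two together. This
contradicts $\Phi(\xi)=0$.

(b) The equation $\xi=L^0\xi$ reads
$\xi_3=\kappa^3(m_4\epsilon_5d_5^{-2}-m_5\epsilon_4d_4^{-2})$, and cyclically. Therefore
\begin{equation}\label{eq:euler}
 \sum_{n\in T}\epsilon_n\,\xi_n\,d_n^{-2}=0.
\end{equation}
Suppose that the $h_k$ are equal. Then the $|\xi_k|$ are equal. We may assume $g_3=g_4$,
and then $\xi_3^3=\xi_4^3$. After multiplication by a constant,
$\xi=(\omega,\bar\omega,u)$, where $\omega$ is a primitive cube root of unity and
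$|u|=1$. On the unit circle $d_n^2=-\xi_k\xi_l|d_n|^2$, so \eqref{eq:euler} becomes
\[
 \epsilon_3\bar\omega\,|d_3|^{-2}+\epsilon_4\omega\,|d_4|^{-2}=-\tfrac13\epsilon_5u^2.
\]
Taking squared moduli, we find
\[
 \tfrac19=|d_3|^{-4}+|d_4|^{-4}-\epsilon_3\epsilon_4|d_3d_4|^{-2}
 \ge|d_3d_4|^{-2}=|1+u+u^2|^{-2}.
\]
This forces $u=1$. Then $\sum m_k\xi_k=0$ gives $m_3=m_4=m_5$, and so
$\langle\xi,\xi\rangle=0$, contrary to \eqref{eq:collinear}.
\end{proof}

\subsection{Exclusion}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Consider the map $y\mapsto(\Phi(y),\langle\one,y\rangle,y_5)$ near $\xi$. The
differentials of its first two components at $\xi$ are $-\frac12\langle h,\cdot\rangle$
and $\langle\one,\cdot\rangle$. They are independent by Lemma~\ref{lem:nondeg}(b). Both
vanish on the vector $\xi$, and the third differential does not. The map is therefore
locally invertible, and \eqref{eq:Phi} together with $y_5=1$ gives
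\[
 y=\xi+O(t^2).
\]

Next regard $Ly$ as a holomorphic function of $(x,y)$ near $(x^0,\xi)$. It is a
combination of the terms $(x_k-x_l)^{-3/2}(y_k-y_l)^{-1/2}$, so it depends on $x$ only
modulo $\one$. By \eqref{eq:collinear}, its differential in $x$ at $(x^0,\xi)$ is
$-\frac32\kappa^2L^0$. This is injective modulo $\one$, by Lemma~\ref{lem:nondeg}(a).
Since $y=\xi+O(t^2)$ and $Ly=\xi+O(t^2)$, we conclude that
\[
 x_k-x_l=x_k^0-x_l^0+O(t^2)\qquad(k,l\in T).
\]
Hence $Lx=L^0x^0+O(t^2)=x^0+O(t^2)$, and the three components of $x-Lx$ agree up to
$O(t^2)$. By \eqref{eq:T} these components are $th_k+o(t)$. So the $h_k$ are equal,
contrary to Lemma~\ref{lem:nondeg}(b).
\end{proof}

\section{The butterfly}\label{sec:butterfly}

\begin{proposition}\label{prop:butterfly}
Pattern \textup{(III)} does not occur.
\end{proposition}

Assume that it does. The crossed pairs are $13$, $14$, $23$, $24$, and $\sum^\times$
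denotes a sum over $k\in\{1,2\}$, $l\in\{3,4\}$. The triangles $125$ and $345$ are the
\emph{wings}. They are interchanged by the symmetry $z\leftrightarrow w$,
$1\leftrightarrow3$, $2\leftrightarrow4$, which preserves the pattern. Put
\[
 u_k=z_k-z_5,\qquad v_k=w_k-w_5.
\]
We have $m_1\zeta_1+m_2\zeta_2=0$. So every side of the wing $125$ satisfies
\begin{equation}\label{eq:wingnorms}
 \|z_{kl}\|=R,\qquad \|w_{kl}\|=\rho_{kl}^2R^{-1},\qquad
 \|Z_{kl}\|=R\rho_{kl}^{-3},\qquad \|W_{kl}\|=(R\rho_{kl})^{-1},
\end{equation}
and
\begin{equation}\label{eq:wing}
 z_1=m_2Z_{12}+m_5Z_{15}+O(t^2),\qquad z_2=m_1Z_{21}+m_5Z_{25}+O(t^2).
\end{equation}

\subsection{The size of the wings}

\begin{lemma}\label{lem:wing}
We have $\rho_{12}=\rho_{15}=\rho_{25}\le1$, and likewise for the other wing.
\end{lemma}

\begin{proof}
If one of the three numbers is less than $1$, then \eqref{eq:wing} shows that they are
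equal. Otherwise \eqref{eq:wing} gives
$\min(\rho_{12},\rho_{15})=\min(\rho_{12},\rho_{25})=1$. The largest of the three is
attained twice, because $w_{12}=w_{15}-w_{25}$. So it remains to exclude
$1=\rho_{12}<\rho_{15}=\rho_{25}$.

In that case the $w$-equations give $w_1,w_2=O(t)$, whereas $\|w_{15}\|>R^{-1}$. Thus
$r_{k5}^2\sim-z_kw_5$ and $w_kz_5=o(1)$ for $k=1,2$. Multiply the $w$-equation of body
$k$ by $m_kz_k$ and its $z$-equation by $-m_kw_k$, and sum over $k=1,2$:
\[
 \sum_{k=1,2}\ \sum_{l=3,4,5}m_km_l\delta_{kl}^3(w_kz_l-z_kw_l)=0.
\]
The terms with $l=5$ are $\sim m_km_5\delta_{k5}$, and the others are $O(t)$. The pair
$15$ is not crossed, so $t=o(\delta_{15})$. It follows that
$\delta_{25}/\delta_{15}\to-m_1/m_2$. But the square of this ratio tends to
$\zeta_1/\zeta_2<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:wingU}
We have $U_{\{1,2,5\}}\sim\dfrac{m_1m_2}{m_1+m_2}\,r_{12}^2$, and likewise for the other
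wing.
\end{lemma}

\begin{proof}
Multiply the equations \eqref{eq:wing} by $m_1v_1$ and $m_2v_2$ and add. This gives
\[
 m_1z_1w_{12}+(m_1z_1+m_2z_2)v_2=U_{\{1,2,5\}}+o(r_{12}^2).
\]
Now use $m_1z_1+m_2z_2=o(z_{12})$ and $m_1z_1\sim m_1m_2z_{12}/(m_1+m_2)$.
\end{proof}

Consequently
\begin{equation}\label{eq:c12}
 c=c_1+c_2,\qquad c_1=\frac{m_1m_2}{m_1+m_2}(r_{12}^0)^2,\qquad
 c_2=\frac{m_3m_4}{m_3+m_4}(r_{34}^0)^2.
\end{equation}
As $c\ne0$, we may assume that $\rho_{34}=1$. We write $\rho=\rho_{12}\le1$.

\subsection{The torque and the masses}
Since $\rho_{34}=1$, the $z$-equations of bodies $3$ and $4$ give $z_3,z_4=O(t)$, and
then $z_5=O(t)$. Using also $\sum m_kz_k=0$, we obtain
\begin{equation}\label{eq:p}
 p:=m_1u_1+m_2u_2=-z_5-m_3u_3-m_4u_4=O(t).
\end{equation}
By \eqref{eq:wingnorms} and the $w$-equation of body $1$, we have $v_1,v_2=O(t)$ and
$\|w_5\|\le(R\rho)^{-1}$.

Multiply the $w$-equation of body $k$ by $m_ku_k$ and its $z$-equation by $-m_kv_k$, and
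sum over $k=1,2$. The result is the balance of torques about body $5$:
\begin{equation}\label{eq:torque}
 p\,w_5-z_5(m_1v_1+m_2v_2)=\sum\nolimits^{\times}m_km_l\tau_{kl},\qquad
 \tau_{kl}:=\delta_{kl}^3(v_ku_l-u_kv_l).
\end{equation}
For a crossed pair $r_{kl}^2\sim-u_kv_l$, and
\begin{equation}\label{eq:tau}
 \tau_{kl}=-\delta_{kl}^3u_kv_l\,(1+O(t^4))\sim\delta_{kl}.
\end{equation}

\begin{lemma}\label{lem:masses}
We have $m_1=m_2$, $m_3=m_4$ and
\begin{equation}\label{eq:signs}
 \delta_{24}\sim-\delta_{13},\qquad \delta_{23}\sim-\delta_{14},\qquad
 \delta_{14}\sim\pm i\delta_{13}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $pw_5=o(t)$. If $\rho>R^{-1}$, this follows from the bounds above.

Let $\rho\le R^{-1}$. For this paragraph only, rotate so that $z_{12}=1$, keeping the same
$t$. This changes neither $pw_5$ nor $U_{\{1,2,5\}}$. Now $z_1,z_2=O(1)$ and
$p,v_1,v_2=O(t^2)$, and $Z_{kl},W_{kl}=O(t)$ on crossed pairs. Let $\partial=s\,d/ds$. For
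every series $f$ we have $\|\partial f\|\le\|f\|$, with equality if $f\to0$. Since
$u_1-u_2=1$,
\[
 \partial u_1=\partial u_2=\frac{\partial p}{m_1+m_2}=O(t^2).
\]
By \eqref{eq:ddelta} and the equations of bodies $1$ and $2$,
\[
 -2\,\partial U_{\{1,2,5\}}
 =\sum_{k=1,2}m_k\Bigl[\bigl(w_5+v_k+O(t)\bigr)\partial u_k+\bigl(z_k+O(t)\bigr)\partial v_k\Bigr]
 =w_5\,\partial p+O(t^2).
\]
The left side is $O(t^2)$ by Lemma~\ref{lem:wingU}, and $\|\partial p\|=\|p\|$. Hence
$pw_5=O(t^2)$.

Thus the left side of \eqref{eq:torque} is $o(t)$ in both cases, and
$\sum^\times m_km_l\delta_{kl}=o(t)$. Divide this by $m_1m_3\delta_{13}$ and pass to the
limit, using $\delta_{kl}^2\sim-1/(u_kv_l)$, $u_2/u_1\to-m_1/m_2$ and
$v_4/v_3\to-m_3/m_4$. With $\alpha=(m_2/m_1)^{3/2}$ and $\beta=(m_4/m_3)^{3/2}$, the
pairs $13$, $24$, $23$, $14$ give, in this order,
\[
 1\pm\alpha\beta\pm i\alpha\pm i\beta=0
\]
for some choice of the three signs. So $\alpha\beta=1$ and $\alpha=\beta$, whence
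$\alpha=\beta=1$. The terms must cancel in pairs, and this is \eqref{eq:signs}.
\end{proof}

Write $m_1=m_2=a$ and $m_3=m_4=b$, so that
\[
 2a+2b+m_5=1,\qquad e=a^2+b^2+4ab+2(a+b)m_5.
\]

\begin{lemma}\label{lem:sym}
We have $\delta_{15}\sim\delta_{25}$, $\delta_{35}\sim\delta_{45}$ and $\rho=1$.
\end{lemma}

\begin{proof}
Since $z_1\sim u_1\sim z_{12}/2$ and $z_2\sim u_2\sim-z_{12}/2$, the equations
\eqref{eq:wing} give
\[
 r_{12}^3=2a+m_5(r_{12}/r_{k5})^3+o(1),\qquad k=1,2.
\]
Let $\mu$ and $\omega$ be the limits of $r_{12}/r_{15}$ and $r_{25}/r_{15}$. Then
$\omega^3=1$. The identity $w_{12}=v_1-v_2$ reads
$r_{12}^2/z_{12}=r_{15}^2/u_1-r_{25}^2/u_2$, and it yields $\mu^2=2(1+\omega^2)$. By
\eqref{eq:c12},
\[
 c_1^3=(a/2)^3(2a+m_5\mu^3)^2.
\]
If $\omega=1$, then $\mu^3=\pm8$ and $c_1^3\ge0$, so $c_1$ is real or has negative real
part. If $\omega\ne1$, then $\mu^3=\pm2\sqrt2\,i$. In this case $c_1$ is not real, and
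\eqref{eq:amgm} gives
\begin{equation}\label{eq:c1}
 |c_1|\le\tfrac a2(2a+3m_5)^{2/3}\le\tfrac a6(1+4a+6m_5)=a^2+\tfrac13ab+\tfrac76am_5.
\end{equation}
The same statements hold for $c_2$, with $a$ and $b$ exchanged.

Suppose that $\omega\ne1$ for one of the wings. As $c_1+c_2$ is real, neither $c_1$ nor
$c_2$ is real. Each of them therefore has negative real part or satisfies its version of
\eqref{eq:c1}. This gives
\[
 c\le a^2+b^2+\tfrac23ab+\tfrac76(a+b)m_5<e,
\]
contrary to Lemma~\ref{lem:c}. So $\omega=1$ for both wings.

If $\rho<1$, then $c_1=0$, which forces $2a=8m_5$. Then
\[
 c=|c_2|\le\tfrac b2(2b+8m_5)^{2/3}=\tfrac b2(2a+2b)^{2/3}<\tfrac b2
 =ab+b^2+\tfrac12bm_5<e,
\]
again a contradiction.
\end{proof}

\subsection{Exclusion}
The two wings now play the same role. We finish by evaluating both sides of
\eqref{eq:torque} at order $t^4$.

\begin{proof}[Proof of Proposition~\ref{prop:butterfly}]
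By \eqref{eq:p}, $u_2=-u_1(1+O(t^2))$ and $z_1+z_2=O(t)$. Adding the equations
\eqref{eq:wing} gives $\delta_{15}^3u_1+\delta_{25}^3u_2=O(t)$. Since
$\delta_{15}\sim\delta_{25}$, it follows that $\delta_{25}=\delta_{15}(1+O(t^2))$. From
$v_k=r_{k5}^2/u_k$ and $W_{k5}=\delta_{k5}/u_k$ we deduce
\[
 v_1+v_2=O(t^3),\qquad W_{15}+W_{25}=O(t^3).
\]
The sum of the $w$-equations of bodies $1$ and $2$ is therefore
$2w_5=b\sum^\times W_{kl}+O(t^3)$. Here $W_{kl}\sim\delta_{kl}/u_k$. Using
\eqref{eq:signs}, and then interchanging the wings, we obtain $u_3+u_4=O(t^3)$ and
\begin{equation}\label{eq:five}
 w_5\sim\frac{b(\delta_{13}+\delta_{14})}{u_1},\qquad
 z_5\sim\frac{a(\delta_{13}-\delta_{14})}{v_3},\qquad \|z_5\|=\|w_5\|=R^{-2}.
\end{equation}
Now \eqref{eq:p} gives $p\sim-z_5$. So the left side of \eqref{eq:torque} is
$-z_5w_5+o(t^4)$.

To compute the right side, define $\sigma$ and $\sigma'$ by $u_2=-u_1(1-\sigma)$ and
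$v_4=-v_3(1-\sigma')$. The relation $p\sim-z_5$ and its analogue for the other wing give
\begin{equation}\label{eq:sigma}
 \sigma\sim-\frac{z_5}{au_1},\qquad \sigma'\sim-\frac{w_5}{bv_3},\qquad
 \sigma,\sigma'=O(t^3).
\end{equation}
Since $u_3+u_4$ and $v_1+v_2$ are $O(t^3)$, we have
\begin{align*}
 z_{24}&=-z_{13}\bigl(1-\sigma+O(t^4)\bigr),& w_{24}&=-w_{13}\bigl(1-\sigma'+O(t^4)\bigr),\\
 z_{23}&=-z_{14}\bigl(1-\sigma+O(t^4)\bigr),& w_{23}&=-w_{14}\bigl(1+\sigma'+O(t^4)\bigr).
\end{align*}
By \eqref{eq:signs} and \eqref{eq:tau}, it follows that
\[
 \tau_{24}=-\tau_{13}\Bigl(1+\frac{\sigma+\sigma'}2+O(t^4)\Bigr),\qquad
 \tau_{23}=-\tau_{14}\Bigl(1+\frac{\sigma-\sigma'}2+O(t^4)\Bigr).
\]
Hence, by \eqref{eq:five} and \eqref{eq:sigma}, the right side of \eqref{eq:torque} is
\[
 -\frac{ab}2\Bigl[(\delta_{13}+\delta_{14})\,\sigma+(\delta_{13}-\delta_{14})\,\sigma'\Bigr]+o(t^4)
 =z_5w_5+o(t^4).
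\]
Comparing the two sides gives $z_5w_5=o(t^4)$, contrary to \eqref{eq:five}.
\end{proof}

This completes the proof of Theorem~\ref{thm:local}, and with it that of
Theorem~\ref{thm:main}.

\end{document}
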